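\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[prop]{Definition}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\onto}{\twoheadrightarrow}
\numberwithin{equation}{section}

\begin{document}
\title{Finite groups with the fewest automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A large group ought to have many symmetries. Conjugation supplies some of them, but it does not see the center. One is thus led to ask how much can be hidden in the center of a finite group without creating new automorphisms. Ledermann and Neumann \cite{LN1,LN2} proved that there is a limit. The order of a finite group $G$ is bounded in terms of the order of $\Aut(G)$ and, as Scott \cite{Sc} had conjectured, the same is true one prime at a time. This allows the following definition:

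\begin{Def}
Let $p$ be a prime and $h\geq 1$. The symbol $g_p(h)$ denotes the least integer $g$ such that $p^h$ divides $|\Aut(G)|$ for every finite group $G$ whose order is divisible by $p^g$. The number $g_p^*(h)$ is defined in the same way, using only $p$-groups $G$.
\end{Def}

Finding these functions is an old problem (see \cite{PSY} for a survey). Green \cite{Gr} gave a quadratic upper bound with leading term $h^2/2$. It was sharpened by Howarth \cite{Ho} and Hyde \cite{Hy}, and for $p$-groups the coefficient of $h^2$ was lowered further, see for example \cite{Ex}. As far as we know, all the upper bounds obtained so far are quadratic and all the lower bounds are linear.

The purpose of this paper is to close this gap. For odd primes the answer is (see Corollary~\ref{cor A}):

\begin{thmA}
If $p$ is odd and $h\geq 4$, then $g_p(h)=\frac{h(h-1)}{2}+1$.
\end{thmA}

The upper bound here is only a slight improvement of Hyde's. The main point is that it is attained. The prime $2$ behaves differently, and for it Green's leading term is too large by a factor of two (see Corollary~\ref{cor B}):

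\begin{thmB}
For all sufficiently large $h$, $g_2(h)=\lceil h/2\rceil^2$.
\end{thmB}

What happens for $p$-groups? It was long conjectured that the order of a non-abelian $p$-group divides the order of its automorphism group. Gonz\'alez-S\'anchez and Jaikin-Zapirain \cite{GJ} disproved this with $p$-groups for which $|\Aut(G)|$ is at most a constant times $|G|^{40/41}$. They asked whether an inequality $|\Aut(G)|\geq |G|^{\alpha}$ holds for some $\alpha>0$. It does not. The growth of $g_p^*$ turns out to be neither linear nor quadratic (see Corollaries~\ref{cor upper} and~\ref{cor C}):

\begin{thmC}
There are absolute constants $c,C>0$ such that, for all $p$ and $h$:
\[c\,h^{4/3}\leq g_p^*(h)\leq C\,h^{4/3}.\]
Moreover, for every $p$ and every $m\geq 5$, there is a $p$-group $G$ with $|G|\geq p^{m^4/2}$ and $|\Aut(G)|\leq p^{23m^3}$.
\end{thmC}

Finally we can put all the primes together and obtain a sharp form of the original theorem of Ledermann and Neumann (see Corollary~\ref{cor D}):

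\begin{thmD}
Let $F(x)$ be the largest order of a finite group with at most $x$ automorphisms. Then:
\[\log_3F(x)=\tfrac12(\log_3x)^2+O(\log x\,\log\log x).\]
\end{thmD}

Our guiding idea comes from the work of Blomgren, Chach\'olski, Farjoun and Segev on idempotent functors \cite{BCFS}. They single out the central extensions $K\subset X\onto D$ with $\Hom(X,K)=0$, which they call surjective generalized subgroups. They classify these by the quotients of the part of the Schur multiplier of $D$ that is prime to $|H_1(D)|$. Along such an extension an automorphism of $D$ has at most one lift, so $K$ adds to the order and not to the symmetry. We show that these extensions give the extremal groups in Theorems A and B. We also show that when the condition $\Hom(X,K)=0$ fails, the growth is subquadratic.

The use of the multiplier and of central automorphisms for upper bounds goes back to \cite{LN2,Gr}, and covering groups with few automorphisms appear in \cite{BW}. Theorems B and D depend on the classification of finite simple groups, while Theorems A and C do not. We do not determine $g_2(h)$ for small $h$, nor the best constants in Theorem C.

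\section{Generalized subgroups}

In this section we fix notation and collect what we need about central extensions. All groups are {\bf finite}. The exponent of the prime $p$ in $|G|$ is denoted by $v_p(G)$, or by $v(G)$ when $p$ is understood. We write $G'$ for the commutator subgroup, $H_i(G)$ for integral homology, and $\rk$ for the rank of an abelian group. Constants implied by $O$ are absolute.

It is convenient to work with:
\[L_p(n):=\max\{v_p(G)\ |\ v_p(\Aut(G))\leq n\}.\]
Then $g_p(h)=L_p(h-1)+1$.

A surjection $X\onto D$ with kernel $K$ is a {\bf generalized subgroup} of $D$ if $K$ is central and $\Hom(X,K)=0$ (see \cite[4.2]{BCFS}). Let $H_{2\setminus1}(D)$ be the quotient of $H_2(D)$ by its Sylow subgroups at the primes dividing $|H_1(D)|$.

\begin{thm}[{\cite[6.4 and 6.6]{BCFS}}]\label{thm BCFS}
Let $D$ be a group.
\begin{enumerate}
\item A generalized subgroup $X\onto D$ with kernel $K$ induces an exact sequence $0\to H_2(X)\to H_2(D)\to K\to 0$.
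\item Every quotient of $H_{2\setminus1}(D)$ is the kernel of a generalized subgroup $X\onto D$.
\end{enumerate}
\end{thm}

The largest of these extensions, with kernel $H_{2\setminus1}(D)$, is called the initial cellular cover of $D$. We measure its $p$-part:

\begin{Def}
If $p$ does not divide $|H_1(D)|$, the {\bf weight} of $D$ is
\[w_p(D):=v_p(D)+v_p(H_2(D)).\]
\end{Def}

\begin{lemma}\label{lem lifts}
Let $Z$ be a characteristic central subgroup of $X$. The kernel of $\Aut(X)\to\Aut(X/Z)$ consists of those maps $x\mapsto xf(x)$, with $f\in\Hom(X,Z)$, that are bijective. In particular it is trivial if $X\onto X/Z$ is a generalized subgroup.
\end{lemma}
\begin{proof}
If $\alpha$ is in the kernel, then $f(x)=x^{-1}\alpha(x)$ takes values in $Z$, and $f$ is a homomorphism because $Z$ is central. The converse is clear.
\end{proof}

The next lemma is classical (compare \cite{Gr,Wi}). We include the short proof.

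\begin{lemma}\label{lem derived}
Let $Z$ be a central $p$-subgroup of $G$ and $P$ a Sylow $p$-subgroup of $G$. Let $s=v(P/Z)$, and assume that $P/Z$ is generated by $d$ elements.
\begin{enumerate}
\item $Z\cap G'=Z\cap P'$.
\item $v(P')\leq ds$ and $v(P')\leq s(s-1)/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
\noindent (1):\quad The transfer $G\to P/P'$ kills $G'$ and sends $z\in Z$ to $z^{|G:P|}P'$.
\smallskip

\noindent (2):\quad Choose $Z=Y_0\subset\cdots\subset Y_s=P$ with $Y_i/Y_{i-1}$ central of order $p$ in $P/Y_{i-1}$. Write $Y_i=\langle y\rangle Y_{i-1}$. Modulo $[Y_{i-1},P]$ the subgroup $Y_{i-1}$ is central. Therefore $x\mapsto[y,x]$ is a homomorphism of $P$ onto $[Y_i,P]/[Y_{i-1},P]$. Its image has exponent at most $p$ and its kernel contains $Y_i$. So the image has order at most $p^{\min(d,s-i)}$. Now sum over $i$.
\end{proof}

\section{Rigid covers}

The initial cellular cover of $D$ can be much larger than $D$, but it inherits the outer automorphisms of $D$. Here we remove these automorphisms, at the price of a normal subgroup of order prime to $p$. The tool is a theorem of Bryant and Kov\'acs \cite{BK}: if $\ell$ is a prime, $W$ is an $\F_\ell$-vector space of dimension at least $2$, and $D\subset\mathrm{GL}(W)$, then there is an $\ell$-group $R$ with $R/\Phi(R)=W$ such that the image of $\Aut(R)$ in $\mathrm{GL}(W)$ is $D$.

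\begin{prop}\label{prop rigid}
Assume that $p$ does not divide $|H_1(D)|$. Then there is a group $X$ with $v_p(X)=w_p(D)$ and $v_p(\Aut(X))\leq v_p(D)$.
\end{prop}
\begin{proof}
Let $K$ be the Sylow $p$-subgroup of $H_2(D)$. By~\ref{thm BCFS}(2) there is a generalized subgroup $E\onto D$ with kernel $K$. Choose a prime $\ell\neq p$ not dividing $|D|$ and a faithful $\F_\ell D$-module $W$ of dimension at least $2$. Let $R$ be as above. The kernel of $\Aut(R)\onto D$ is an $\ell$-group, by Burnside's theorem on automorphisms that are trivial on $R/\Phi(R)$. Hence $v_p(\Aut(R))=v_p(D)$, and the surjection splits by the Schur--Zassenhaus theorem. Let $E$ act on $R$ through such a splitting and put
\[X:=R\rtimes E.\]
Then $v_p(X)=w_p(D)$.

The subgroup $R$ is a normal Sylow subgroup of $X$. Since $D$ is faithful on $W$, the centralizer of $R$ is $Z(R)\times K$. So $R$ and $K$ are characteristic. Any homomorphism $X\to K$ is trivial on $R$ and on $E$. By~\ref{lem lifts}, $\Aut(X)$ therefore embeds in $\Aut(R\rtimes D)$.

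An automorphism of $R\rtimes D$ that is trivial on $R$ is also trivial modulo the centralizer of $R$, which is $Z(R)$. Such automorphisms correspond to crossed homomorphisms $D\to Z(R)$, and so they form an $\ell$-group. Consequently $v_p(\Aut(X))\leq v_p(\Aut(R))=v_p(D)$.
\end{proof}

\begin{cor}\label{cor lower}
Let $n\geq 2$.
\begin{enumerate}
\item If $p$ is odd, then $L_p(n)\geq n(n+1)/2$.
\item $L_2(n)\geq k(k+2)$, where $k=\lfloor n/2\rfloor$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $D=V\rtimes T$, where $V$ is an elementary abelian $p$-group and $|T|$ is prime to $p$. The Sylow $p$-subgroup of $H_2(D)$ is the group of coinvariants $(\Lambda^2V)_T$.
\smallskip

\noindent (1):\quad Take $V=\F_p^n$ and $T=\{\pm1\}$. Then $H_1(D)=T$, and $T$ acts trivially on $\Lambda^2V$. Thus $w_p(D)=n+\binom n2$.
\smallskip

\noindent (2):\quad Take $V=\F_4^k$ and $T=\F_4^{\times}$, so that again $H_1(D)=T$. After extending scalars from $\F_2$ to $\F_4$, the module $V$ splits into two eigenspaces $U_1$ and $U_2$ of dimension $k$, with mutually inverse characters of order $3$. The trivial part of the exterior square is $U_1\otimes U_2$. Thus $w_2(D)=2k+k^2$.
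\smallskip

In both cases we conclude by~\ref{prop rigid}.
\end{proof}

\section{Central automorphisms}

We now turn to upper bounds. The first step is to see what a homomorphism into the center costs. This will be enough to prove Theorem A.

\begin{Def}
A group is {\bf reduced} (at $p$) if it has no non-trivial abelian $p$-group as a direct factor.
\end{Def}

Any group is a product $A\times G_0$ of an abelian $p$-group $A$ and a reduced group $G_0$.

\begin{lemma}\label{lem factor}
Let $G=A\times G_0$, where $A$ is a non-trivial abelian $p$-group. Let $r$ be the rank of the Sylow $p$-subgroup of $Z(G_0)$. Then:
\[v(\Aut(G))\geq v(\Aut(G_0))+v(A)-1+r.\]
\end{lemma}
\begin{proof}
The maps $(x,y)\mapsto(\alpha(x),\beta(y)f(x))$, with $\alpha\in\Aut(A)$, $\beta\in\Aut(G_0)$ and $f\in\Hom(A,Z(G_0))$, form a subgroup of $\Aut(G)$. The number of choices for $f$ is a multiple of $p^r$. It remains to show that $v(\Aut(A))\geq v(A)-1$. Write $A=\langle a\rangle\oplus A_1$ with $a$ of maximal order. The automorphisms that fix $A_1$ pointwise and send $a$ into $a+\langle pa\rangle+A_1$ form a subgroup of order $|A|/p$.
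\end{proof}

For a reduced group $G$ we use the following notation:
\begin{itemize}
\item $Z$ is the Sylow $p$-subgroup of the center of $G$, and $Z_0=Z\cap G'$;
\item $B$ is the Sylow $p$-subgroup of $H_1(G)$, regarded as a quotient of $G$.
\end{itemize}
Note that $Z/Z_0$ embeds in $B$ and that $\Hom(G,Z)=\Hom(B,Z)$. Part (1) of the next lemma is due to Adney and Yen \cite{AY}.

\begin{lemma}\label{lem reduced}
Let $G$ be reduced and $v(\Aut(G))\leq n$.
\begin{enumerate}
\item The maps $x\mapsto xf(x)$, for $f\in\Hom(G,Z)$, form a $p$-subgroup of $\Aut(G)$ of order $|\Hom(B,Z)|$.
\item $\rk(B)\,\rk(Z)\leq n$.
\item If $\exp(Z)\leq\exp(B)$, then $v(Z)\leq n$.
\item $v(Z/Z_0)\leq n$ and $v(G)\leq 2n+v(Z_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\noindent (1):\quad By Fitting's lemma, the image of a high power of $f$ is a direct factor of $G$. This factor lies in $Z$, and so it is trivial. If $xf(x)=1$, then $x=f(x)^{-1}$, and iterating gives $x=1$. So all these maps are bijective and we can apply~\ref{lem lifts}.
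\smallskip

\noindent (2)--(4):\quad By (1), $|\Hom(B,Z)|\leq p^n$. The order of $\Hom(B,Z)$ is at least $p^{\rk(B)\rk(Z)}$. It is at least $|Z|$ if $\exp(Z)\leq\exp(B)$, and at least $|B|$ otherwise. In both cases it is at least $|Z/Z_0|$. Finally, the inner automorphisms give $v(G/Z)\leq n$.
\end{proof}

\begin{prop}\label{prop general}
Let $n=v(\Aut(G))$.
\begin{enumerate}
\item If $n\geq1$, then $v(G)\leq\max\{2n,\,n(n+1)/2\}$.
\item If $n=0$ and $p$ divides $|G|$, then $G$ is the product of $\Z/p$ and a group of order prime to $p$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\beta(n)=\max\{2n,n(n+1)/2\}$. We first show that $v(G)\leq\beta(n)$ for reduced $G$ and all $n\geq0$. Let $s=v(G/Z)\leq n$. By~\ref{lem derived}, $v(Z_0)\leq s(s-1)/2$. There are two possibilities:
\begin{itemize}
\item $s\leq n-1$:\quad By~\ref{lem reduced}(4), $v(G)\leq s+\frac{s(s-1)}2+n\leq\frac{n(n+1)}2$.
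\item $s=n$:\quad If $\exp(Z)\leq\exp(B)$, then $v(G)\leq2n$ by~\ref{lem reduced}(3). Assume that $\exp(Z)>\exp(B)$. The inner automorphisms form a normal subgroup of index prime to $p$. Hence the automorphisms in~\ref{lem reduced}(1) are inner, and they fix $Z$ pointwise. This means that every homomorphism $B\to Z$ kills $Z/Z_0$. These homomorphisms separate the elements of $B$, so $Z=Z_0$. Thus $v(G)\leq n+\frac{n(n-1)}2$.
\end{itemize}

Now let $G=A\times G_0$, with $G_0$ reduced and $A$ an abelian $p$-group with $a=v(A)\geq1$. We use~\ref{lem factor}. If $r\geq1$, then $a\leq n$ and $v(G)\leq a+\beta(n-a)\leq\beta(n)$. If $r=0$, then $v(G_0)\leq v(\Aut(G_0))\leq n-a+1$, and so $v(G)\leq n+1$. Both statements follow.
\end{proof}

Since $2n\leq n(n+1)/2$ for $n\geq3$, Proposition~\ref{prop general} and Corollary~\ref{cor lower} give Theorem A:

\begin{cor}\label{cor A}
If $p$ is odd and $n\geq3$, then $L_p(n)=n(n+1)/2$.
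\end{cor}

\section{Centers of small rank}

If $p$ divides $|H_1(G)|$, the results of the previous section bound the rank of the center. A center of small rank can be large only by having a large exponent. Our goal in this section is to show that this is an inefficient way to be large. We descend the Frattini series to a subgroup with few generators, keeping track of the exponent lost at each step. That the deep terms of this series are well behaved is an idea from the theory of powerful $p$-groups \cite{LM}.

\begin{lemma}\label{lem module}
Let $E$ be an elementary abelian $p$-group, $I\subset\Z E$ the augmentation ideal, and $M$ a $\Z E$-module of $p$-power order with fixed submodule $M^E$.
\begin{enumerate}
\item If $v(M/M^E)\leq jk$, where $j,k\geq1$ are integers, then $p^{j+k+1}$ annihilates $M^E\cap IM$.
\item If $IM\subset p^2M$, then $pIM=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
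For $x\in E$ put $\nu_x=1+x+\cdots+x^{p-1}$. Then $\nu_x(x-1)=0$, and $\nu_x$ acts on $M^E$ as multiplication by $p$.
\smallskip

\noindent (1):\quad Let $\bar M=M/M^E$. We argue by induction on $j$. There are two possibilities:
\begin{itemize}
\item $v((x-1)\bar M)\leq k$ for all $x$:\quad This includes the case $j=1$. Here $p^k(x-1)M\subset M^E$. Applying $\nu_x$ gives $p^{k+1}(x-1)M=0$. Hence $p^{k+1}IM=0$.
\item $v((x-1)\bar M)>k$ for some $x$:\quad Consider the submodule $M_1=\nu_xM$. We have $M_1/M_1^E\cong\nu_x\bar M$, which is a quotient of $\bar M/(x-1)\bar M$. Thus $v(M_1/M_1^E)\leq(j-1)k$. If $z\in M^E\cap IM$, then $pz=\nu_xz$ lies in $M_1^E\cap IM_1$, and the inductive assumption applies.
\end{itemize}

\noindent (2):\quad Let $\delta=x-1$. Expanding $(1+\delta)^p=1$ gives $p\delta M\subset\delta^2M$. By hypothesis $\delta^2M\subset p^2\delta M$. Therefore $p\delta M=p(p\delta M)$, and this forces $p\delta M=0$.
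\end{proof}

\begin{lemma}\label{lem step}
Let $H$ be a $p$-group and $Z$ a central subgroup with $v(H/Z)\leq k^2$, where $k\geq1$ is an integer. Let $Z\subset N\trianglelefteq H$, with $H/N$ elementary abelian, and let $z\in Z\cap H'$.
\begin{enumerate}
\item $z^{p^{2k+2}}\in N'$.
\item If $H$ acts trivially on $N/N'N^{p^2}$, then $z^{p^2}\in N'$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may divide by $N'$, and so assume that $N$ is abelian. It is then a module $M$ over $E=H/N$, with $IM=[N,H]$ and $Z\subset M^E$. The group $H/[N,H]$ has class at most two and its $p$-th powers are central. So its commutator subgroup has exponent at most $p$. Thus $z^p\in M^E\cap IM$. Now apply~\ref{lem module}, with $j=k$ in part (1).
\end{proof}

\begin{prop}\label{prop rank}
Let $n\geq2$. Let $P$ be a $p$-group and $Z$ a central subgroup such that $v(P/Z)\leq n$ and $r:=\rk(Z)\leq n$. Then:
\[v(Z\cap P')\leq3n\sqrt r+O(r\sqrt n\,\log n).\]
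\end{prop}
\begin{proof}
We may assume that $r\geq1$. Put $N_0=P$, and define $N_{i+1}$ by $N_{i+1}/Z=\Phi(N_i/Z)$. These are normal subgroups of $P$, each generated by at most $2n$ elements. Put $t=\lceil\log_2(2n)\rceil+1$.

We claim that $N_t$ acts trivially on $A_i:=N_i/N_i'N_i^{p^2}$ for every $i$. The group $P/Z$ acts on the vector space $A_i/pA_i$ through a subgroup of $1+J$, where $J$ is an algebra of strictly upper triangular matrices with $J^{2n}=0$. The quotient $(1+J^a)/(1+J^{2a})$ is elementary abelian. By induction $N_j$ maps into $1+J^{2^j}$, and so $N_{t-1}$ acts trivially on $A_i/pA_i$. Since $p^2A_i=0$, the automorphisms of $A_i$ that are trivial on $A_i/pA_i$ form an elementary abelian $p$-group. The claim follows.

Let $e=\lceil n/\sqrt r\,\rceil$. There is an index $i$ with $t\leq i<t+e$ and $v(N_i/N_{i+1})\leq n/e$. Then $N_i/Z$ is generated by at most $n/e$ elements. By~\ref{lem derived}(2), $v(N_i')\leq n^2/e$.

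Let $k=\lceil\sqrt n\,\rceil$. We pass from $N_0$ to $N_i$ using~\ref{lem step}(1) for the first $t$ steps and~\ref{lem step}(2) for the remaining ones. This shows that the $p^u$-th power of any element of $Z\cap P'$ lies in $N_i'$, where $u=t(2k+2)+2e$. As $Z\cap P'$ is abelian of rank at most $r$:
\[v(Z\cap P')\leq ru+\frac{n^2}e\leq3n\sqrt r+2r+rt(2k+2).\qedhere\]
\end{proof}

Part (2) of the following corollary is the upper bound in Theorem C.

\begin{cor}\label{cor upper}
Let $n\geq2$ and $v(\Aut(G))\leq n$.
\begin{enumerate}
\item If $p$ divides $|H_1(G)|$, then $v(G)=O(n^{3/2}\log n)$.
\item If $G$ is a $p$-group, then $v(G)=O(n^{4/3})$.
\end{enumerate}
\end{cor}
\begin{proof}
Write $G=A\times G_0$, with $A$ an abelian $p$-group and $G_0$ reduced. Let $Z$, $Z_0$ and $B$ refer to $G_0$, and put $r=\rk(Z)$. By~\ref{lem factor} and~\ref{lem reduced}(4):
\[v(G)\leq3n+1+v(Z_0).\]
By~\ref{lem derived}(1), $Z_0=Z\cap P'$ for a Sylow $p$-subgroup $P$ of $G_0$. Moreover $v(P/Z)\leq n$.
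\smallskip

\noindent (1):\quad Either $A\neq1$ or $B\neq1$. So $r\leq n$, by~\ref{lem factor} or by~\ref{lem reduced}(2). Apply~\ref{prop rank}.
\smallskip

\noindent (2):\quad Now $P=G_0$ is generated by $d=\rk(B)$ elements, and $dr\leq n$. If $d\leq n^{1/3}$, then $v(Z_0)\leq dn\leq n^{4/3}$ by~\ref{lem derived}(2). Otherwise $r\leq n^{2/3}$, and~\ref{prop rank} gives $v(Z_0)\leq3n^{4/3}+O(n^{7/6}\log n)$.
\end{proof}

\section{Groups without subgroups of index two}

In this section $p=2$. In view of~\ref{cor upper}(1), what remains is to find the largest weight of a group $D$ for which $|H_1(D)|$ is odd. We use two consequences of the classification of finite simple groups:
\begin{itemize}
\item[(a)] If $M$ is a faithful irreducible $\F_2\Gamma$-module, then $|H^1(\Gamma,M)|<|M|$ (Aschbacher and Guralnick \cite{AG}).
\item[(b)] The multiplier of a non-abelian simple group $T$ is generated by two elements (see \cite[Section 6.1]{GLS}).
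\end{itemize}
By a theorem of Schur, the square of the exponent of $H_2(T)$ divides $|T|$. So (b) implies that $v(H_2(T))\leq v(T)$.

Let $k(D)$ be the number of factors of order $4$ in a chief series of $D$. Let $b(D)$ be the sum of the numbers $v(N)$ over all the factors $N$ of this series which are non-abelian or have order $2^a$ with $a\geq3$. Then $2k(D)+b(D)\leq v(D)$. Also $b(D)\neq1$, since the order of a non-abelian simple group is divisible by $4$.

\begin{prop}\label{prop weight}
Assume that $|H_1(D)|$ is odd. Put $k=k(D)$ and $b=b(D)$. Then:
\[w_2(D)\leq k(k+2)+\frac{b^2}6+3b.\]
\end{prop}
\begin{proof}
The proof is by induction on $|D|$. Let $N$ be a minimal normal subgroup of $D$. Put $\bar D=D/N$, $\bar k=k(\bar D)$, $\bar b=b(\bar D)$, and $a=v(N)$. By the Lyndon--Hochschild--Serre spectral sequence, $\Delta:=w_2(D)-w_2(\bar D)$ satisfies:
\begin{equation}\label{eq LHS}
\Delta\leq a+v\big(H_1(\bar D,H_1(N))\big)+v\big(H_2(N)_{D}\big).
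\end{equation}
We must show that $\Delta$ is at most the increase of the claimed bound.
\begin{itemize}
\item $|N|$ is odd:\quad Then $\Delta\leq0$.
\item $|N|=2$:\quad Then $D\onto\bar D$ is a generalized subgroup, and $\Delta=0$ by~\ref{thm BCFS}(1).
\item $N$ is non-abelian:\quad Then $H_1(N)=0$, and $v(H_2(N))\leq a$ by (b). So $\Delta\leq2a$, while $b=\bar b+a$.
\end{itemize}

In the remaining cases $N$ is an irreducible $\F_2\bar D$-module of dimension $a\geq2$. Let $N^*$ be its dual and $C\subset\bar D$ the kernel of the action. The group $H_1(\bar D,N)$ is dual to $H^1(\bar D,N^*)$, and the inflation-restriction sequence gives:
\[\dim H^1(\bar D,N^*)\leq\dim H^1(\bar D/C,N^*)+\dim\Hom_{\bar D}(C,N^*).\]
The endomorphism field of $N^*$ has dimension at most $a$. Hence the last term is at most $aj$, where $j$ is the number of factors isomorphic to $N^*$ in a chief series of $\bar D$. Further, $H_2(N)_D=(\Lambda^2N)_D$ is dual to a subspace of $\Hom_D(N,N^*)$, so it has dimension at most $a$.
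\begin{itemize}
\item $a=2$:\quad Since $D$ has no subgroup of index $2$, the group $\bar D/C$ has order $3$ and $H^1(\bar D/C,N^*)=0$. Also $\dim\Lambda^2N=1$ and $j\leq\bar k$. By~\eqref{eq LHS}, $\Delta\leq2\bar k+3$. This is the increase of $k(k+2)$ from $\bar k$ to $\bar k+1$.
\item $a\geq3$:\quad Here $aj\leq\bar b$. By (a) and~\eqref{eq LHS}, $\Delta\leq\bar b+3a$. As $a\geq3$, this is at most the increase of $b^2/6+3b$ from $\bar b$ to $\bar b+a$.\qedhere
\end{itemize}
\end{proof}

With $n=h-1$, the next statement is Theorem B.

\begin{cor}\label{cor B}
For all sufficiently large $n$, $L_2(n)=\lfloor n/2\rfloor(\lfloor n/2\rfloor+2)$.
\end{cor}
\begin{proof}
Denote the right hand side by $\lambda$, and note that $\lambda\geq(n-1)(n+3)/4$. By~\ref{cor lower}, $L_2(n)\geq\lambda$.

Let $v(\Aut(G))\leq n$. If $|H_1(G)|$ is even, then $v(G)<\lambda$ for large $n$, by~\ref{cor upper}(1). Assume that $|H_1(G)|$ is odd. Let $Z$ be the Sylow $2$-subgroup of the center of $G$ and $D=G/Z$. Then $G\onto D$ is a generalized subgroup, and so $v(G)\leq w_2(D)$ by~\ref{thm BCFS}(1). Moreover $2k+b\leq v(D)\leq n$, where $k=k(D)$ and $b=b(D)$.

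If $b=0$, then $w_2(D)\leq\lambda$ by~\ref{prop weight}. If $2\leq b\leq n$, the same proposition gives:
\[w_2(D)\leq\frac{(n-b)(n-b+4)}4+\frac{b^2}6+3b.\]
This is a convex function of $b$. Its values at $b=2$ and $b=n$ are $n^2/4+17/3$ and $n^2/6+3n$. Both are less than $\lambda$ when $n\geq31$.
\end{proof}

\section{Explicit examples}

The groups of Section 3 have many automorphisms of order prime to $p$, and they are not $p$-groups. For Theorems C and D we need groups whose whole automorphism group is small. Instead of adding a normal subgroup, we now make the extension rigid by choosing its kernel to be a suitable quotient of the multiplier. The quotient is read off from a graph, as in Mekler's construction \cite{Me}.
\smallskip

\noindent{\bf The construction.}
Let $A$ be a non-zero free $\Z/q$-module with a perfect bilinear form $\langle\, ,\rangle$, and let $S\subset\Aut(A)$ be a group of isometries. Let $m\geq5$, and regard $1,\ldots,m$ as the consecutive vertices of a cycle. Let $\Omega$ be the set of pairs $(i,j)$ such that $i<j$ and $i$ is not adjacent to $j$. It has $m(m-3)/2$ elements. Put:
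\[V=A_1\oplus\cdots\oplus A_m\quad(A_i=A),\qquad K=(\Z/q)^{\Omega}.\]
Define $\gamma:V\times V\to K$ by $\gamma(x,y)_{ij}=\langle x_i,y_j\rangle$. Let $N$ be the set $V\times K$ with the multiplication
\[(x,\kappa)(y,\kappa')=(x+y,\ \kappa+\kappa'+\gamma(x,y)).\]
The group $S$ acts on $N$, diagonally on $V$ and trivially on $K$. We set $G=N\rtimes S$. The commutator of two elements of $N$ that lie over $x$ and $y$ is the element $[x,y]\in K$ with coordinates:
\begin{equation}\label{eq comm}
[x,y]_{ij}=\langle x_i,y_j\rangle-\langle y_i,x_j\rangle.
\end{equation}

\begin{lemma}\label{lem construction}
In this group:
\begin{enumerate}
\item The centralizer in $G$ of the preimage of $A_i$ is the preimage in $N$ of $A_{i-1}\oplus A_i\oplus A_{i+1}$, with indices taken modulo $m$.
\item $N'=K=Z(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
An element that acts trivially on $A_i\subset V$ lies in $N$, since $S$ is faithful on $A$. By~\eqref{eq comm} and the perfectness of the form, $[A_i,y]=0$ if and only if $y_j=0$ for all $j\neq i$ that are not adjacent to $i$. This proves (1), and it follows that $Z(G)=K$. Finally, for $(i,j)\in\Omega$, the commutators $[A_i,A_j]$ fill the $(i,j)$-th summand of $K$.
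\end{proof}

\noindent{\bf Examples of prime power order.}
A non-trivial $p$-group never satisfies $\Hom(G,Z(G))=0$. We come close to this by giving $H_1(G)$ bounded exponent and $Z(G)$ very large exponent. As in \cite{GJ}, the groups are finite quotients of $p$-adic analytic groups. Here, however, the dimension of the center is quadratic in the dimension of the rest.

\begin{prop}\label{prop pgroup}
Let $q=p^e$, and let $A=(\Z/q)^2$ with the determinant form. Let $S$ be generated by
\[u_+=\begin{pmatrix}1&p\\0&1\end{pmatrix}\qquad\text{and}\qquad u_-=\begin{pmatrix}1&0\\p&1\end{pmatrix}.\]
Then $G$ is a $p$-group, $v(G)\geq em^2/2$, and $|\Aut(G)|\leq p^{20em+3m^3}$.
\end{prop}
\begin{proof}
The group $S$ lies in the kernel of $\mathrm{SL}_2(\Z/q)\to\mathrm{SL}_2(\Z/p)$. So it is a $p$-group of order at most $p^{3e}$. We have $v(G)\geq v(N)=em(m+1)/2$. Let $a_i,b_i\in N$ lift the standard basis of $A_i$. Since $K=N'$, these elements together with $u_+$ and $u_-$ generate $G$.

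We claim that $p^3$ annihilates $H_1(G)$. The classes of $a_i$ and $b_i$ are killed by $p$, since $(u_+-1)A+(u_--1)A=pA$. Put $\lambda=1+p^2$ and $t=\mathrm{diag}(\lambda,\lambda^{-1})$, and let $\mu$ be an integer inverse to $\lambda$ modulo $q$. A direct computation gives $u_+u_-=u_-^{\mu}\,t\,u_+^{\mu}$, and so $t\in S$. Furthermore $tu_+t^{-1}=u_+^{\lambda^2}$ and $t^{-1}u_-t=u_-^{\lambda^2}$. Thus the classes of $u_\pm$ are killed by $\lambda^2-1=p^2(p^2+2)$. This number is not divisible by $p^4$, which proves the claim.

By~\ref{lem lifts}, the kernel of $\Aut(G)\to\Aut(G/K)$ has order at most
\[|\Hom(G,K)|\leq p^{3(2m+2)\cdot m(m-3)/2}\leq p^{3m^3}.\]

It remains to count the possible images modulo $K$ of the generators under an automorphism $\alpha$. For each of $u_+$, $u_-$, $a_1$ and $b_1$ there are at most $|G/K|\leq p^{(2m+3)e}$ possibilities. Suppose that $\alpha(a_i)$ and $\alpha(b_i)$ are given modulo $K$. As $K$ is central, their common centralizer is then determined. By~\ref{lem construction}(1), it contains $K$ with index $p^{6e}$, and it contains $\alpha(a_{i+1})$ and $\alpha(b_{i+1})$. So there are at most $p^{12e}$ possibilities for these two elements modulo $K$. Altogether the image of $\Aut(G)$ in $\Aut(G/K)$ has order at most
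\[p^{4(2m+3)e+12e(m-1)}=p^{20em}.\qedhere\]
\end{proof}

Taking $e=m^2$, we complete the proof of Theorem C:

\begin{cor}\label{cor C}
For all $p$ and $m\geq5$, there is a $p$-group $G$ with $|G|\geq p^{m^4/2}$ and $|\Aut(G)|\leq p^{23m^3}$. In particular $g_p^*(23m^3+1)>m^4/2$. Since $g_p^*$ is non-decreasing, $g_p^*(h)\geq ch^{4/3}$ for an absolute constant $c>0$.
\end{cor}

\noindent{\bf Examples with a subgroup of index two.}
Now let $A=\F_3$ with the form $\langle a,a'\rangle=aa'$, let $S=\{\pm1\}$, and let $m\geq8$. Let $z\in K$ be the element all of whose coordinates are $1$, and put $X=G/\langle z\rangle$.

\begin{prop}\label{prop three}
$|X|=2\cdot3^{m(m-1)/2-1}$ and $|\Aut(X)|\leq4m\,3^m$.
\end{prop}
\begin{proof}
The order of $X$ is clear. The subgroup $K/\langle z\rangle$ is the commutator subgroup of the normal Sylow $3$-subgroup, so it is characteristic. Since $H_1(X)=S$, the map $X\onto V\rtimes S$ is a generalized subgroup. By~\ref{lem lifts}, an automorphism of $X$ is therefore determined by the linear map $\alpha$ that it induces on $V$ and by the image in $V\rtimes S$ of the generator of $S$. For the latter there are at most $3^m$ choices. We show that there are at most $4m$ maps $\alpha$.

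By~\eqref{eq comm}, the coordinates $c_{ij}$ of a commutator $[x,y]$ satisfy the Pl\"ucker relation $c_{13}c_{57}-c_{15}c_{37}+c_{17}c_{35}=0$. The elements $\pm z$ do not satisfy it. Hence $[x,y]\in\langle z\rangle$ only if $[x,y]=0$, and so $\alpha$ preserves the relation $[x,y]=0$.

Let $x\in V$ have support $\Sigma\neq\emptyset$, and put $C(x)=\{y\in V\ |\ [x,y]=0\}$. If $|\Sigma|=1$, then $\dim C(x)=3$. Assume that $|\Sigma|\geq2$, and let $y\in C(x)$. Outside $\Sigma$, the vector $y$ is supported on the common neighbours of $\Sigma$. On $\Sigma$, the ratio $y_i/x_i$ is constant on each component of the non-adjacency graph of $\Sigma$. The cycle has no triangles, so there are at most two such components, and if there are two, then $\Sigma$ has no common neighbour. The cycle has no squares, so in any case $\Sigma$ has at most one common neighbour. Thus $\dim C(x)\leq2$.

It follows that $\alpha$ permutes the lines $A_i$ by one of the $2m$ symmetries of the cycle. Suppose that this symmetry is trivial, so that $\alpha=\mathrm{diag}(t_1,\ldots,t_m)$. Then the automorphism multiplies the $(i,j)$-th generator of $K/\langle z\rangle$ by $t_it_j$. It must respect the relation $z=0$, so $t_it_j$ is independent of $(i,j)\in\Omega$. For any two vertices there is a third one adjacent to neither. Hence all the $t_i$ are equal and $\alpha=\pm1$.
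\end{proof}

We finish with Theorem D:

\begin{cor}\label{cor D}
$\log_3F(x)=\frac12(\log_3x)^2+O(\log x\,\log\log x)$.
\end{cor}
\begin{proof}
For the lower bound, take in~\ref{prop three} the largest $m$ with $4m\,3^m\leq x$. This gives $m=\log_3x-O(\log\log x)$.

For the upper bound let $|\Aut(G)|\leq x$. Put $n_p=v_p(\Aut(G))$ and $y_p=n_p\ln p$, so that $\sum_py_p\leq\ln x$. Suppose that $n_p\geq1$. By~\ref{prop general}(1) and~\ref{cor B}, we have $v_p(G)\leq n_p^2/2+O(n_p)$ if $p$ is odd, and $v_2(G)\leq n_2^2/4+O(n_2)$. Since $4\ln2>2\ln3$, in both cases:
\[v_p(G)\ln p\leq\frac{y_p^2}{2\ln3}+O(y_p).\]
The sum of these terms is at most $(\ln x)^2/(2\ln3)+O(\ln x)$.

Let $f$ be the product of the primes $p$ that divide $|G|$ and have $n_p=0$. By~\ref{prop general}(2), these primes contribute a direct factor $\Z/f$ to $G$ and nothing else. So $\prod_{p|f}(p-1)\leq x$. As $p\leq(p-1)^2$ for odd $p$, we get $f\leq2x^2$. Therefore $\log_3|G|\leq\frac12(\log_3x)^2+O(\log x)$.
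\end{proof}

\end{document}
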